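\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\q}{\mathsf{q}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{On the existence and number of resonances of floating and submerged bodies in deep water}
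\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The response of a body to linear water waves continues meromorphically to complex frequencies, and its poles are called resonances. They are widely computed and are used to describe transient motions, but their existence has been proved only in special or perturbative situations. We show that every Lipschitz body in deep water has infinitely many resonances. The body may be submerged or surface-piercing, fixed or freely floating, and it may have several components. In terms of the parameter $\nu=\omega^2/g$, the number of resonances of modulus at most $r$ has exact order $r$ in two dimensions and $r^2$ in three dimensions. In two dimensions we also prove an asymptotic law with bounded remainder: the sum of $\Im(1/\nu)$ over these resonances equals $(2h/\pi)\log r+\mathcal O(1)$, where $h$ is the depth of the lowest point of the body. The resonances therefore determine the draught.
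\end{abstract}

\section{Introduction}

The interaction of small-amplitude waves with ships and offshore structures is described by a boundary value problem for the Laplace equation, with the frequency appearing in the boundary conditions \cite{john,kmv}. Its solution operator has a meromorphic continuation to complex frequencies \cite{lvh,hl}. The poles are known as resonances, or scattering frequencies. They account for the peaks in the response of a structure \cite{mciver} and for its damped oscillations \cite{mu}. The singularity expansion method represents transient motions by a sum over them \cite{hazardloret,met}. We refer to \cite{bfp} for recent computations of resonances and to \cite{mot} for recent work on the underlying scattering problem.

These works leave open a basic question: does a given body have any resonances, and if so, how many? Resonances can be read off from explicit solutions, such as the one for a vertical barrier \cite{ursell}. They can also be obtained by perturbation, for instance for a deeply immersed elastic body \cite{vl}. We know of no proof that a general body has even one resonance, and of no bound on the growth of their number. The acoustic version of the question has a long history. For smooth obstacles in $\R^d$ the counting function is $\mathcal O(r^d)$ \cite{melrose,vodev}. In even dimensions this order is attained by every obstacle \cite{chr1,chr2}, while in odd dimensions the general lower bound is of order $r^{d-1}$ \cite{lp,beale}. Those theorems do not apply to water waves, whose generator is a nonlocal operator on the free surface. In this paper we answer the question in deep water for bodies of arbitrary shape. We prove matching upper and lower bounds in two and three dimensions, and we identify the leading coefficient of a weighted count in two dimensions (Theorem \ref{thm_main}).

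Section 1.1 states the problem and the result, and Section 1.2 outlines the argument. Section 2 treats the continuation of the Green operator in the absence of a body. In Section 3 we identify the resonances with the zeros of a scattering determinant and find its growth on the negative axis. In Section 4 we count the zeros. One determinant estimate is deferred to the Appendix.

\subsection{Problem setup and main results}

Let $n\in\{1,2\}$ be the number of horizontal dimensions, and let $\HH=\{(x,y):x\in\R^n,\ y<0\}$. The water occupies $\Omega\subset\HH$.

\begin{assumption}\label{assump_geometry}
The set $\Omega$ is open and connected, and has Lipschitz boundary. The immersed part of the body, $B:=\HH\setminus\overline\Omega$, is bounded and nonempty.
\end{assumption}

We denote by $S:=\partial\Omega\cap\HH$ the wetted surface and by $F:=\partial\Omega\cap\{y=0\}$ the free surface. The depth of the lowest point of the body is
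\[
h_B:=\max\{|y|:(x,y)\in\overline B\}.
\]
For time dependence $e^{-i\omega t}$, put $\nu=\omega^2/g$, where $g$ is the acceleration of gravity. The velocity potential satisfies
\begin{equation}\label{eq_bvp}
\left\{
\begin{aligned}
&\Delta u=0 &&\text{in }\Omega,\\
&\partial_yu=\nu u &&\text{on }F,\\
&\partial_{\mathbf n}u=\mathbf q\cdot Z(\nu)\,\q(u) &&\text{on }S,
\end{aligned}
\right.
\end{equation}
where $\mathbf n$ points out of the water and
\[
\q(u):=\int_Su\,\mathbf q\,dS,\qquad Z(\nu):=\nu(\mathbf k-\nu\mathbf m)^{-1}.
\]
The last condition in \eqref{eq_bvp} results from eliminating the $p$ displacement amplitudes of the body from its equations of motion \cite{john}. The vector $\mathbf q$ lists the normal components of the admissible rigid motions, $\mathbf m$ is the mass matrix, and $\mathbf k$ is the hydrostatic restoring matrix. A fixed body corresponds to $p=0$ and $\partial_{\mathbf n}u=0$. We require the equilibrium to be stable in the weak sense that $\mathbf k\ge0$.

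\begin{assumption}\label{assump_motion}
$\mathbf q\in L^\infty(S;\R^p)$, and $\mathbf m,\mathbf k$ are real symmetric $p\times p$ matrices with $\mathbf m>0$ and $\mathbf k\geq0$.
\end{assumption}

Let $E$ be the Hilbert space of functions on $\Omega$ with $\nabla u\in L^2(\Omega)$ and $u|_F\in L^2(F)$. The bilinear form of \eqref{eq_bvp} is
\begin{equation}\label{eq_form}
a_\nu[u,v]:=\int_\Omega\nabla u\cdot\nabla v-\nu\int_Fuv-Z(\nu)\q(u)\cdot\q(v).
\end{equation}
Fix a half-ball $U=\HH\cap\{|x|^2+y^2<a^2\}$ such that $\overline B\subset\{|x|^2+y^2<a^2\}$. For $0<\arg\nu<2\pi$, that is, for $\Im\omega>0$, the form is coercive. Given $f\in H^1(U\cap\Omega)^*$, there is then a unique $u\in E$ with $a_\nu[u,v]=\langle f,v\rangle$ for all $v\in E$. We set $R(\nu)f:=u|_{U\cap\Omega}$.

The operator $R(\nu)$ continues meromorphically to the logarithmic cover of $\C\setminus\{0\}$ (Proposition \ref{prop_fredholm}). By a \emph{resonance} we mean a pole with $-\pi<\arg\nu<0$, which we regard as a point of the lower half-plane $\C_-$. These poles are the frequencies with $\Re\omega>0$ and $\Im\omega<0$. We list them as $\nu_1,\nu_2,\dots$, repeated according to the order of vanishing of the scattering determinant (Proposition \ref{prop_det}), and we put
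\[
\cN(r):=\#\{j:1\le|\nu_j|\le r\}.
\]

\begin{theorem}\label{thm_main}
Let Assumptions \ref{assump_geometry} and \ref{assump_motion} hold.
\begin{enumerate}
\item There are $c,C,\varepsilon>0$ such that, for all large $r$,
\begin{equation}\label{eq_main1}
c\,r^n\le\cN(r)\le C\,r^n .
\end{equation}
The lower bound still holds if we count only the resonances with $-\pi+\varepsilon\le\arg\nu_j\le-\varepsilon$ when $n=1$, and only those with $-\pi+\varepsilon\le\arg\nu_j\le-\frac\pi2-\varepsilon$ when $n=2$.
\item If $n=1$, then
\begin{equation}\label{eq_main2}
\sum_{1\le|\nu_j|\le r}\Im\frac1{\nu_j}=\frac{2h_B}{\pi}\log r+\mathcal O(1),\qquad r\to\infty .
\end{equation}
\end{enumerate}
\end{theorem}

\begin{remark}
The number of resonant frequencies of modulus at most $\omega_0$ thus has exact order $\omega_0^{2n}$, and a positive proportion of them stay at a fixed angle from the real axis. The coefficient in \eqref{eq_main2} depends on nothing but the draught. It is the same for a fixed body and a freely floating one, and it does not change when further bodies are added at smaller depth. The depth $h_B$ plays a role similar to that of the length of the support of a potential on the line \cite{zworski}.
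\end{remark}

\begin{remark}
Assumption \ref{assump_geometry} allows corners, moonpools and several components, and we impose no condition excluding trapped modes. It does not allow plates of zero thickness. We do not treat water of finite depth, and we do not claim that $\cN(r)/r^n$ has a limit.
\end{remark}

\subsection{Main idea of proof}

Without a body, the Green operator is a Cauchy integral over the horizontal wavenumber. We continue it through the positive axis by deforming the contour, which adds a residue built from the progressive waves $e^{\nu(y+i\alpha\cdot x)}$, $|\alpha|=1$. The body is represented by an operator supported in $U$, so the resonances become the characteristic values of a Fredholm family. Comparing this family on two adjacent sheets shows that they are the zeros in $\C_-$ of
\[
\fs(\nu)=\det\big(I-i\cT(\nu)\big),
\]
where $\cT(\nu)$ is the scattering amplitude, an operator on $L^2(\mathbf S^{n-1})$. The proof then rests on three facts.
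\begin{itemize}
\item On the positive axis, conservation of energy gives $|\fs|=1$.
\item On the negative axis $\cT$ is self-adjoint, so no factor of the determinant has modulus less than one. The waves grow exponentially with depth there, and a variational formula bounds their scattering amplitude from below in terms of their energy inside $B$. As a result, $\log|\fs(-\sigma)|$ has order $\sigma^n$.
\item An auxiliary determinant, holomorphic across the positive axis, gives the upper bound in \eqref{eq_main1}. It also controls $\log|\fs|$ in the mean.
\end{itemize}
Carleman's formula \cite{levin} converts the difference between the two half-axes into a count of zeros.

Several of these ideas come from acoustic scattering. Positivity of the scattering amplitude at imaginary frequency is due to Lax and Phillips \cite{lp} and Beale \cite{beale}. Christiansen \cite{chr1} combined it with function theory in a sector to obtain lower bounds in even dimensions. Upper bounds by singular value estimates for Fredholm determinants go back to Melrose and Vodev \cite{melrose,vodev}. The additional ingredients here are a formulation that covers Lipschitz surface-piercing bodies and their motions, the two-sided estimate of Section 3.3, and a splitting that gives the order $r^n$ of the free surface instead of the order $r^{n+1}$ of the fluid.

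\subsection{Notations}

\subsubsection{Geometries}
The waterplane is $\Sigma:=\{y=0\}\setminus F$; it is empty for a submerged body. The logarithmic cover of $\C\setminus\{0\}$ is $\cR$. The physical sheet $\cR_0:=\{0<\arg\nu<2\pi\}$ is identified with $\C\setminus[0,\infty)$, and negative numbers are always taken in $\cR_0$. We write
\[
\delta(\nu):=|\sin(\tfrac12\arg\nu)|.
\]
We fix $\nu_*\geq1$ such that $Z$ is holomorphic and bounded for $|\nu|\ge\nu_*$. The set $\mathbf S^0=\{\pm1\}$ carries the counting measure.

\subsubsection{Function spaces}
We put $\cH:=H^1(U)$. The space $E_0$ is defined like $E$, with $\HH$ and $\{y=0\}$ in place of $\Omega$ and $F$. The restriction map is $\rho:E_0\to\cH$. Dual pairings $\langle\cdot,\cdot\rangle$ are bilinear, and for operators involving dual spaces a star denotes the transpose.

\subsubsection{Operators and others}
The singular values of a bounded operator are $\mu_j(A):=\inf\{\|A-A'\|:\operatorname{rank}A'<j\}$. We use the inequalities $\mu_{j+k-1}(A+A')\le\mu_j(A)+\mu_k(A')$ and $\mu_{j+k-1}(AA')\le\mu_j(A)\mu_k(A')$, and Weyl's inequality $|\det(I+A)|\le\prod_j(1+\mu_j(A))$; see \cite[Appendix B]{dz}. Constants $c,C>0$ may depend on the body and on $U$.

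\section{Preliminaries}

\subsection{The Green operator without a body and its continuation}

For $\nu\in\cR_0$ and $s,t\geq0$ we have
\begin{equation}\label{eq_sector}
\Re\big(e^{-i(\arg\nu-\pi)/2}(s-\nu t)\big)=\delta(\nu)\,(s+|\nu|t).
\end{equation}
Hence the operator $A_0(\nu):E_0\to E_0^*$ of the form $\int_\HH\nabla u\cdot\nabla v-\nu\int_{y=0}uv$ is invertible. Define
\[
\G(\nu):=\rho A_0(\nu)^{-1}\rho^*:\cH^*\to\cH .
\]
For $\nu\in\C$ and $\alpha\in\mathbf S^{n-1}$, let $e_{\nu,\alpha}(x,y):=e^{\nu(y+i\alpha\cdot x)}$. This function is harmonic and satisfies $\partial_ye_{\nu,\alpha}=\nu e_{\nu,\alpha}$. Introduce $\Phi(\nu):L^2(\mathbf S^{n-1})\to\cH$ and $\Psi(\nu):\cH^*\to L^2(\mathbf S^{n-1})$ by
\[
\Phi(\nu)\varphi:=\int e_{\nu,\alpha}\,\varphi(\alpha)\,d\alpha,\qquad(\Psi(\nu)f)(\alpha):=\langle f,e_{\nu,-\alpha}\rangle ,
\]
and put $\Pi(\nu):=(2\pi)^{-n}\nu^{n-1}\Phi(\nu)\Psi(\nu)$. These operators are entire in $\nu$, with norms at most $Ce^{C|\nu|}$. For $n=1$ they have rank at most two. For $n=2$, write $\alpha=(\cos\vartheta,\sin\vartheta)$. Shifting $\vartheta$ by $\pm i$ gives
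\begin{equation}\label{eq_Phi}
\|\Phi(\nu)e^{ik\vartheta}\|_\cH\le Ce^{C|\nu|-|k|},\qquad k\in\mathbf Z .
\end{equation}
In both cases $\Phi$ and $\Pi$ are entire with values in the trace class.

\begin{lemma}\label{lem_green}
There is an operator $\G_D$, independent of $\nu$, such that
\begin{equation}\label{eq_cauchy}
\G(\nu)=\G_D+\int_0^\infty\frac{\Pi(k)}{k-\nu}\,dk,\qquad\nu\in\cR_0,
\end{equation}
with the integral converging weakly. For every bounded measurable function $m$,
\begin{equation}\label{eq_multiplier}
\Big\|\int_0^\infty m(k)\frac{\Pi(k)}{k+1}\,dk\Big\|\le C\sup|m|.
\end{equation}
The family $\G$ continues holomorphically to $\cR$, the difference $\G(\nu)-\G(-1)$ is compact, and
\begin{equation}\label{eq_jump}
\G(e^{-2\pi i}\nu)=\G(\nu)+2\pi i\,\Pi(\nu).
\end{equation}
\end{lemma}

\begin{proof}
Let $\Lambda=\sqrt{-\Delta_x}$, and let $P:H^{1/2}(\R^n)\to E_0$ be the harmonic extension $Pf=e^{y\Lambda}f$. The space $E_0$ is the direct sum of the range of $P$ and the functions with zero trace. The Fourier transform in $x$ shows that this sum is orthogonal for $A_0(\nu)$, and that $P^*A_0(\nu)P=\Lambda-\nu$. Therefore
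\[
\G(\nu)=\G_D+\rho P(\Lambda-\nu)^{-1}P^*\rho^*,
\]
where $\G_D$ comes from the Dirichlet problem. In polar coordinates,
\[
\rho P\,m(\Lambda)(\Lambda+1)^{-1}P^*\rho^*=\int_0^\infty m(k)\frac{\Pi(k)}{k+1}\,dk .
\]
This proves \eqref{eq_cauchy} and \eqref{eq_multiplier}.

For any $K>0$, the part of \eqref{eq_cauchy} over $(K,\infty)$ is holomorphic in $|\nu|<K$. In the part over $(0,K)$ we may push the contour off the real axis, since $\Pi$ is entire. This continues $\G$ across the positive axis from either side. The residue theorem gives \eqref{eq_jump}, which in turn defines $\G$ on all of $\cR$.

Finally, for $\nu\in\cR_0$,
\begin{equation}\label{eq_difference}
\G(\nu)-\G(-1)=\int_0^\infty\frac{\nu+1}{k-\nu}\,\frac{\Pi(k)}{k+1}\,dk .
\end{equation}
By \eqref{eq_multiplier}, this is the norm limit of the integrals over $(0,K)$, which are compact. Compactness on the rest of $\cR$ follows by continuity and \eqref{eq_jump}.
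\end{proof}

\subsection{A bound for subharmonic functions}

\begin{lemma}\label{lem_subharmonic}
Let $O\subset\C$ be a connected open set, $z_0\in O$, and $O'\subset O$ compact. There is a constant $C$ with the following property. If $f$ is holomorphic in $O$, $A>0$, and
\[
\iint_O\log^+|f|\le A,\qquad\log|f(z_0)|\ge-A,
\]
then $\iint_{O'}\big|\log|f|\big|\le CA$, and $f$ has at most $CA$ zeros in $O'$.
\end{lemma}

\begin{proof}
By the mean value inequality, the subharmonic functions $A^{-1}\log|f|$ are locally uniformly bounded above. No sequence of them tends to $-\infty$ at $z_0$. The compactness theorem for subharmonic functions \cite[Theorem 3.2.12]{hormander} shows that they form a bounded set in $L^1_{loc}(O)$. To count zeros, test $\Delta\log|f|$ against a nonnegative cutoff equal to one on $O'$.
\end{proof}

\section{The scattering determinant and its asymptotics}

\subsection{Integral formulation of the resonance problem}

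The domain $U\cap\Omega$ is connected and Lipschitz. Hence $\|u\|_{H^1(U\cap\Omega)}\le C\|u\|_E$, and there is a bounded extension operator $J:H^1(U\cap\Omega)\to\cH$ that commutes with complex conjugation. Let
\[
Qu:=u-J(u|_{U\cap\Omega}).
\]
This is a projection of $\cH$ onto the functions that vanish in $U\cap\Omega$. The map $u\mapsto(u|_\Omega,Q\rho u)$ is an isomorphism of $E_0$ onto $E\times\operatorname{Ran}Q$.

Let $(u,v)_\cH:=\int_U(\nabla u\cdot\nabla v+uv)$ and
\[
b_\nu[u,v]:=\int_B\nabla u\cdot\nabla v-\nu\int_\Sigma uv .
\]
Define $\W(\nu):\cH\to\cH^*$ by
\begin{equation}\label{eq_W}
\langle\W(\nu)u,v\rangle:=b_\nu[u,v]+Z(\nu)\q(u)\cdot\q(v)-(Qu,Qv)_\cH .
\end{equation}
Then $\tilde A(\nu):=A_0(\nu)-\rho^*\W(\nu)\rho$ is the operator of the form
\begin{equation}\label{eq_tilde}
\tilde a_\nu[u,v]=a_\nu[u|_\Omega,v|_\Omega]+(Q\rho u,Q\rho v)_\cH .
\end{equation}
In other words, $\tilde A(\nu)$ is the direct sum of the problem \eqref{eq_bvp} and an invertible problem inside the body that does not depend on $\nu$. Put
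\[
\M(\nu):=I-\G(\nu)\W(\nu):\cH\to\cH .
\]

\begin{proposition}\label{prop_fredholm}
For $\nu\in\cR_0$ the operators $\tilde A(\nu)$ and $\M(\nu)$ are invertible. With $\tilde\G(\nu):=\rho\tilde A(\nu)^{-1}\rho^*$, we have
\begin{equation}\label{eq_inverse}
\M(\nu)^{-1}=I+\tilde\G(\nu)\W(\nu),\qquad\|\tilde\G(\nu)\|\le\frac C{\delta(\nu)}\quad(|\nu|\geq1).
\end{equation}
The families $\M(\nu)^{-1}$ and $R(\nu)$ continue meromorphically to $\cR$, with principal parts of finite rank. A point with $-\pi<\arg\nu<0$ is a resonance if and only if $\M(\nu)$ is not invertible.
\end{proposition}

\begin{proof}
Diagonalize $\mathbf k$ with respect to $\mathbf m$. For $z\in\C^p$, the number $-Z(\nu)z\cdot\bar z$ is then a combination, with nonnegative coefficients, of numbers $-\nu/(\kappa-\nu)$ with $\kappa\geq0$. Their arguments lie between $0$ and $\arg\nu-\pi$. Together with \eqref{eq_sector}, this gives
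\[
\Re\big(e^{-i(\arg\nu-\pi)/2}\,\tilde a_\nu[u,\bar u]\big)\geq\delta(\nu)\big(\|\nabla u\|_{L^2(\Omega)}^2+|\nu|\|u\|^2_{L^2(F)}+\|Q\rho u\|_\cH^2\big).
\]
The Lax--Milgram theorem yields the invertibility of $\tilde A(\nu)$ and the bound in \eqref{eq_inverse}. The resolvent identities
\[
\tilde\G=\G+\G\W\tilde\G=\G+\tilde\G\W\G
\]
give the formula for $\M^{-1}$, and also $\tilde\G=\M^{-1}\G$.

The difference $\M(\nu)-\M(-1)$ is compact, by Lemma \ref{lem_green} and the compactness of the trace $\cH\to L^2(\Sigma)$. The only poles of $\M$ come from $Z$. They lie over the positive axis and have finite rank. By the meromorphic Fredholm theorem \cite{gs}, \cite[Appendix C]{dz}, the inverse $\M^{-1}$ is meromorphic on $\cR$ with principal parts of finite rank. The same then holds for $\tilde\G=\M^{-1}\G$. Because of \eqref{eq_inverse}, the families $\M^{-1}$ and $\tilde\G$ have the same poles wherever $\W$ is holomorphic.

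Finally, \eqref{eq_tilde} shows that $\tilde\G(\nu)-JR(\nu)J^*$ does not depend on $\nu$. Since $J$ has a bounded left inverse, $R$ and $\tilde\G$ have the same poles.
\end{proof}

\subsection{Properties of the scattering determinant}

Define
\[
\T(\nu):=\W(\nu)\M(\nu)^{-1},\qquad\cT(\nu):=\Big(\frac\nu{2\pi}\Big)^{n-1}\Psi(\nu)\T(\nu)\Phi(\nu),
\]
and
\[
\fs(\nu):=\det\big(I-i\cT(\nu)\big).
\]
The function $\fs$ is meromorphic on $\cR$ and holomorphic on $\cR_0$. Unless stated otherwise, we regard it as a function on $\cR_0=\C\setminus[0,\infty)$.

\begin{proposition}\label{prop_det}
The following statements hold.
\begin{enumerate}
\item A point $\nu\in\C_-$ is a resonance if and only if $\fs(\nu)=0$. The order of the zero is the Gohberg--Sigal multiplicity of the corresponding characteristic value of $\M$.
\item The function $\fs$ extends holomorphically from $\C_-$ across $(0,\infty)$, and the extension has modulus one there.
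\item For $\sigma>0$, the operator $\cT(-\sigma)$ is self-adjoint. If $\lambda_j$ are its eigenvalues, then
\begin{equation}\label{eq_product}
|\fs(-\sigma)|=\prod_j(1+\lambda_j^2)^{1/2}\geq1 .
\end{equation}
\item For $\nu\in\cR_0$ with $|\nu|\ge\nu_*$,
\begin{equation}\label{eq_sbound}
\log|\fs(\nu)|\le C|\nu|^n\big(1+|\log\delta(\nu)|\big)^n .
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
For $\nu\in\cR_0$, the jump formula \eqref{eq_jump} gives
\begin{equation}\label{eq_factor}
\M(e^{-2\pi i}\nu)=\big(I-2\pi i\,\Pi(\nu)\T(\nu)\big)\M(\nu).
\end{equation}
The second factor is invertible. The first has determinant $\fs(\nu)$, because $\det(I+AA')=\det(I+A'A)$. This proves statement 1.

On $\cR_0$ we have $\T=\W+\W\tilde\G\W$. This operator is symmetric, and its complex conjugate is $\T(\bar\nu)$. Since $\overline{e_{\nu,\alpha}}=e_{\bar\nu,-\alpha}$, the Hilbert space adjoint of $\cT(\nu)$ is $\cT(\bar\nu)$. Statement 3 follows.

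Now let $k>0$. We mark by $+$ the values at $\arg\nu=0$ and by $-$ the values at $\arg\nu=2\pi$, both with $|\nu|=k$. For $k$ outside a discrete set,
\[
\T_+-\T_-=\T_+(\G_+-\G_-)\T_-=2\pi i\,\T_+\Pi(k)\T_- .
\]
Hence $\cT_+-\cT_-=i\cT_+\cT_-$, which means $(I+i\cT_+)(I-i\cT_-)=I$. As $\cT_+$ is the adjoint of $\cT_-$, the operator $I-i\cT_-$ is an isometry, and its determinant has modulus one. A meromorphic function that has modulus one on a dense subset of a ray has no poles on that ray. This proves statement 2.

By \eqref{eq_inverse}, $\|\T(\nu)\|\le C|\nu|^2/\delta(\nu)$. Thus $\|\cT(\nu)\|\le A:=Ce^{C|\nu|}/\delta(\nu)$. For $n=1$ this gives $|\fs|\le(1+A)^2$. For $n=2$, \eqref{eq_Phi} gives $\mu_j(\cT)\le Ae^{-j/2}$ after enlarging $C$, so that
\[
\log|\fs|\le\sum_j\log(1+Ae^{-j/2})\le C\big(1+\log(1+A)\big)^2 .
\]
In both cases \eqref{eq_sbound} follows.
\end{proof}

\subsection{Asymptotics on the negative axis}

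Fix $\sigma>0$. For $z\in\C^p$ write $|z|_\sigma^2:=-Z(-\sigma)z\cdot\bar z$, so that $0\le|z|^2_\sigma\le C|z|^2$. We also write
\[
b[u]:=b_{-\sigma}[u,\bar u]=\int_B|\nabla u|^2+\sigma\int_\Sigma|u|^2,\qquad
\mathcal E[v]:=\int_\Omega|\nabla v|^2+\sigma\int_F|v|^2 .
\]
If $u=\Phi(-\sigma)\varphi$, the quadratic form of $\Psi\T\Phi(-\sigma)$ at $\varphi$ is $\langle\T(-\sigma)u,\bar u\rangle$.

\begin{lemma}\label{lem_variational}
Let $u=\Phi(-\sigma)\varphi$. Then
\begin{equation}\label{eq_variational}
\langle\T(-\sigma)u,\bar u\rangle=b[u]+\max_{v\in E}\Big\{2\Re b_{-\sigma}[u,\overline{Jv}]-\mathcal E[v]-|\q(u)+\q(v)|_\sigma^2\Big\}.
\end{equation}
In particular, for $\sigma\geq1$,
\begin{equation}\label{eq_twosided}
b[u]-C|\q(u)|^2\le\langle\T(-\sigma)u,\bar u\rangle\le C\sigma\,b[u].
\end{equation}
\end{lemma}

\begin{proof}
The form $\tilde a_{-\sigma}$ is real and positive definite, and $\T=\W+\W\tilde\G\W$. Therefore
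\[
\langle\T u,\bar u\rangle=\langle\W u,\bar u\rangle+\max_{v\in E_0}\big\{2\Re\langle\W u,\rho\bar v\rangle-\tilde a_{-\sigma}[v,\bar v]\big\}.
\]
Inserting \eqref{eq_W} and \eqref{eq_tilde}, we see that $\langle\T u,\bar u\rangle$ is the maximum over $v\in E_0$ of
\[
b[u]+2\Re b_{-\sigma}[u,\bar v]-\mathcal E[v]-|\q(u)+\q(v)|_\sigma^2-\|Qu+Q\rho v\|_\cH^2 .
\]
The function $u$ is harmonic and satisfies $\partial_yu=-\sigma u$. Green's formula thus gives $b_{-\sigma}[u,w]=0$ for every $w\in\operatorname{Ran}Q$, and so $b_{-\sigma}[u,\bar v]=b_{-\sigma}[u,\overline{Jv}]$. The component $Q\rho v$ now appears only in the last term. Maximizing over it removes that term and proves \eqref{eq_variational}.

The choice $v=0$ gives the lower bound in \eqref{eq_twosided}. For the upper bound, use
\[
|b_{-\sigma}[u,\overline{Jv}]|^2\le b[u]\,b[Jv]\le C\sigma\,b[u]\,\mathcal E[v].\qedhere
\]
\end{proof}

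\begin{remark}
The proof shows that the right side of \eqref{eq_variational} does not depend on the extension $J$ or on $U$. By analyticity, the same is true of $\cT$ and $\fs$, and hence of the resonances and their multiplicities.
\end{remark}

\begin{proposition}\label{prop_negative}
As $\sigma\to\infty$,
\begin{align}
\log|\fs(-\sigma)|&=4h_B\,\sigma+\mathcal O(\log\sigma)&&\text{if }n=1,\label{eq_neg1}\\
\log|\fs(-\sigma)|&\geq c\,\sigma^2&&\text{if }n=2.\label{eq_neg2}
\end{align}
\end{proposition}

\begin{proof}
Case 1: $n=1$. Here $u=e^{-\sigma y}(\varphi_+e^{-i\sigma x}+\varphi_-e^{i\sigma x})$. The gradients of the two terms are orthogonal at every point, so
\[
|\nabla u|^2=2\sigma^2e^{-2\sigma y}\|\varphi\|^2,\qquad|u|^2\le2e^{-2\sigma y}\|\varphi\|^2 .
\]
Let $I(\sigma):=\int_Be^{-2\sigma y}$. The boundary is Lipschitz at a lowest point of $\overline B$. Hence $B$ contains a disc of radius $c/\sigma$ within distance $1/\sigma$ of that point, and
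\[
c\,\sigma^{-2}e^{2\sigma h_B}\le I(\sigma)\le Ce^{2\sigma h_B}.
\]
It follows that
\begin{equation}\label{eq_b2d}
c\,e^{2\sigma h_B}\|\varphi\|^2\le2\sigma^2I(\sigma)\|\varphi\|^2\le b[u]\le C\sigma^2e^{2\sigma h_B}\|\varphi\|^2 .
\end{equation}
We apply the $W^{1,1}$ trace inequality to $e^{-2\sigma y}$ on the part of $S$ where $y\le-h_B/2$, and we bound the rest of $S$ trivially. This gives
\[
|\q(u)|^2\le C\|\varphi\|^2\int_Se^{-2\sigma y}\,dS\le C\|\varphi\|^2\big(\sigma I(\sigma)+e^{\sigma h_B}\big)\le\frac C\sigma\,b[u].
\]
By \eqref{eq_twosided} and \eqref{eq_b2d}, for large $\sigma$ both eigenvalues of the $2\times2$ matrix $\cT(-\sigma)$ lie between $ce^{2\sigma h_B}$ and $C\sigma^3e^{2\sigma h_B}$. Now \eqref{eq_product} gives \eqref{eq_neg1}.

\medskip
Case 2: $n=2$. Choose $x_0\in\R^2$ and $\eta,h>0$ such that $B$ contains the cylinder $\{|x-x_0|<\eta\}\times(-h-\eta,-h)$. Let $V_\sigma$ be the space of densities
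\[
\varphi=e^{i\sigma\alpha\cdot x_0}\sum_{|k|\le\sigma\eta-1}\varphi_ke^{ik\vartheta}\qquad\text{with}\qquad\q(\Phi(-\sigma)\varphi)=0 .
\]
For large $\sigma$, $\dim V_\sigma\geq\sigma\eta$. In polar coordinates $(\varrho,\beta)$ centred at $x_0$, the Jacobi--Anger formula gives
\[
u=\Phi(-\sigma)\varphi=2\pi e^{-\sigma y}\sum_k(-i)^k\varphi_kJ_k(\sigma\varrho)e^{ik\beta},
\]
where $J_k$ are the Bessel functions. Integrating $|\partial_yu|^2$ over the cylinder, we obtain
\[
b[u]\geq c\,e^{2\sigma h}\sum_k|\varphi_k|^2\int_0^{\sigma\eta}J_k(t)^2\,t\,dt .
\]
For $k\geq1$, Lommel's formula gives $\int_0^kJ_k(t)^2t\,dt=\frac12k^2J_k'(k)^2$. Moreover $k^{2/3}J_k'(k)$ tends to a positive limit \cite[Chapters V and VIII]{watson}. Hence
\[
\inf_{k\in\mathbf Z}\int_0^{|k|+1}J_k(t)^2\,t\,dt>0 .
\]
By \eqref{eq_twosided}, $\langle\T u,\bar u\rangle\geq ce^{2\sigma h}\|\varphi\|^2$ on $V_\sigma$. The min--max principle shows that $\cT(-\sigma)$ has at least $\sigma\eta$ eigenvalues of modulus at least $ce^{2\sigma h}$. Now \eqref{eq_product} gives \eqref{eq_neg2}.
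\end{proof}

\section{Counting the resonances}

\subsection{The upper bound}

The estimate \eqref{eq_sbound} alone does not control the zeros close to the positive axis. To count them, we factor $\fs$ through a function that is holomorphic across that axis and has no zeros on the physical sheet.

\begin{lemma}\label{lem_jost}
For every large $r$ there is a holomorphic function $\fd=\fd_r$ on $\{\nu\in\cR:r/10<|\nu|<10r\}$ with the following properties. For $\nu\in\cR_0$ in this range,
\begin{equation}\label{eq_jost1}
\fd(e^{-2\pi i}\nu)=\fd(\nu)\,\fs(\nu)
\end{equation}
and
\begin{equation}\label{eq_jost2}
\big|\log|\fd(\nu)|\big|\le Cr^n\big(1+|\log\delta(\nu)|\big)^{n+1},
\end{equation}
where $C$ does not depend on $r$.
\end{lemma}

\begin{proof}
See Appendix A.
\end{proof}

\begin{corollary}\label{cor_upper}
For all large $r$, the number of resonances with $r/e\le|\nu_j|\le er$ is at most $Cr^n$, and
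\begin{equation}\label{eq_mean}
\int_{\log r-1}^{\log r+1}\int_0^\pi\big|\log|\fs(e^{t-i\theta})|\big|\,d\theta\,dt\le Cr^n .
\end{equation}
\end{corollary}

\begin{proof}
We apply Lemma \ref{lem_subharmonic} to $f(z)=\fd(re^z)$, with
\[
O=(-2,2)+i(-\tfrac{3\pi}2,\tfrac{3\pi}2),\qquad O'=[-1,1]+i[-\pi,0],\qquad z_0=i\pi .
\]
By \eqref{eq_jost1}, \eqref{eq_jost2} and \eqref{eq_sbound}, for $z\in O$ with $\Im z\neq0$ we have
\[
\log^+|f(z)|\le Cr^n\big(1+\big|\log|\Im z|\big|\big)^{n+1}.
\]
The right side is integrable over $O$. Also $\log|f(z_0)|\geq-Cr^n$ by \eqref{eq_jost2}. Hence $f$ has at most $Cr^n$ zeros in $O'$, and $\iint_{O'}|\log|f||\le Cr^n$.

By \eqref{eq_jost1}, the zeros of $\fs$ in question are zeros of $f$ in $O'$ of the same order. Further, for $0<\theta<\pi$,
\[
\log|\fs(e^{t-i\theta})|=\log|\fd(e^{t-i\theta})|-\log|\fd(e^{t+i(2\pi-\theta)})| .
\]
We have just bounded the integral of the absolute value of the first term. The second term is controlled by \eqref{eq_jost2}. This proves \eqref{eq_mean}.
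\end{proof}

\subsection{A Carleman formula for the resonances}

Write $\nu_j=|\nu_j|e^{-i\theta_j}$, with $0<\theta_j<\pi$.

\begin{proposition}\label{prop_carleman}
There are $r_*$ and $C$ such that, for all $r_2>r_1\geq r_*$,
\begin{equation}\label{eq_carleman}
\Bigg|(-1)^{n+1}\sum_{r_1\le|\nu_j|\le r_2}\frac{\sin n\theta_j}{|\nu_j|^n}-\frac n{2\pi}\int_{r_1}^{r_2}\frac{\log|\fs(-\sigma)|}{\sigma^{n+1}}\,d\sigma\Bigg|\le C .
\end{equation}
\end{proposition}

\begin{proof}
Let $v(t,\theta):=\log|\fs(e^{t-i\theta})|$ on $\R\times[0,\pi]$. By Proposition \ref{prop_det}, $v$ is harmonic near both edges of the strip and $v(t,0)=0$. Its Laplacian is $2\pi$ times the counting measure of the points $(\log|\nu_j|,\theta_j)$.

Choose a smooth function $\chi$ with $0\le\chi\le1$ that equals one on $[\log r_1,\log r_2]$ and vanishes outside $[\log r_1-1,\log r_2+1]$. We may assume that $\chi'$ and $\chi''$ are bounded by an absolute constant. The function $\psi:=\chi(t)e^{-nt}\sin n\theta$ vanishes on both edges, and
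\[
\Delta\psi=(\chi''-2n\chi')\,e^{-nt}\sin n\theta .
\]
Green's formula gives
\[
2\pi\sum_j\psi(\log|\nu_j|,\theta_j)=\iint v\,\Delta\psi+(-1)^{n+1}n\int\chi(t)e^{-nt}v(t,\pi)\,dt .
\]
The function $\Delta\psi$ is supported where $t$ lies in one of the two transition intervals of $\chi$. So the double integral is bounded, by \eqref{eq_mean}. The contribution of these intervals to the sum is bounded by Corollary \ref{cor_upper}. Their contribution to the last integral is bounded because $0\le v(t,\pi)\le Ce^{nt}$, by \eqref{eq_product} and \eqref{eq_sbound}. The substitution $\sigma=e^t$ now gives \eqref{eq_carleman}.
\end{proof}

\subsection{Proof of Theorem \ref{thm_main}}

By Proposition \ref{prop_det}, $\fs$ has finitely many zeros in each closed half-annulus $\{1\le|\nu|\le r,\ \Im\nu\le0\}$. Summing the bound of Corollary \ref{cor_upper} over the radii $r,r/e,r/e^2,\dots$ therefore gives $\cN(r)\le C_0r^n$ for some $C_0$.

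For the lower bound, Proposition \ref{prop_negative} gives $\log|\fs(-\sigma)|\geq c\sigma^n$ for large $\sigma$. We use \eqref{eq_carleman} with $r_1=r/L$ and $r_2=r$. The integral there is at least $c\log L$. So we can fix $L$ such that, for all large $r$,
\begin{equation}\label{eq_lower}
\sum_{r/L\le|\nu_j|\le r}\frac{(-1)^{n+1}\sin n\theta_j}{|\nu_j|^n}\geq2 .
\end{equation}
Let $I_\varepsilon=[\varepsilon,\pi-\varepsilon]$ if $n=1$, and $I_\varepsilon=[\frac\pi2+\varepsilon,\pi-\varepsilon]$ if $n=2$. Let $\cN_\varepsilon(r)$ count the resonances with $1\le|\nu_j|\le r$ and $\theta_j\in I_\varepsilon$. For $\theta\in(0,\pi)\setminus I_\varepsilon$ we have $(-1)^{n+1}\sin n\theta\le2\varepsilon$. Hence \eqref{eq_lower} implies
\[
2\le(L/r)^n\big(\cN_\varepsilon(r)+2\varepsilon C_0r^n\big).
\]
If $2\varepsilon C_0L^n\le1$, this gives $\cN_\varepsilon(r)\geq(r/L)^n$. Statement 1 is proved.

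Finally, let $n=1$, so that $\sin\theta_j/|\nu_j|=\Im(1/\nu_j)$. By \eqref{eq_carleman} and \eqref{eq_neg1},
\[
\sum_{1\le|\nu_j|\le r}\Im\frac1{\nu_j}=\frac1{2\pi}\int_{r_*}^r\frac{4h_B\sigma+\mathcal O(\log\sigma)}{\sigma^2}\,d\sigma+\mathcal O(1)=\frac{2h_B}\pi\log r+\mathcal O(1).
\]
This is statement 2. \qed

\appendix
\setcounter{secnumdepth}{0}
\section{Appendix}

\subsection{Appendix A: Proof of Lemma \ref{lem_jost}}
\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}

\begin{proof}[Proof of Lemma \ref{lem_jost}]
Throughout, $r/10<|\nu|<10r$, where $r\geq10\nu_*$ is large.

\medskip
Step 1: We split off the high wavenumbers. Let $K\geq20$ be a constant to be chosen. Dividing the integral \eqref{eq_difference} at $k=Kr$, we write
\[
\G(\nu)=\G(-1)+\G_{lo}(\nu)+\G_{hi}(\nu).
\]
The term $\G_{hi}$ is single-valued and holomorphic, and $\|\G_{hi}\|\le C/K$ by \eqref{eq_multiplier}. The contour deformation in Lemma \ref{lem_green} shows that $\G_{lo}$ is holomorphic on our part of $\cR$, with values in the trace class.

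Define $\Theta:\cH\to\cH^*$ by $\langle\Theta u,v\rangle=\int_\Sigma uv$. The trace maps $\cH$ into $H^{1/2}$ of a ball in $\R^n$. The embedding of this space into $L^2$ has singular values $\mathcal O(j^{-1/(2n)})$. Hence $\mu_j(\Theta)\le Cj^{-1/n}$. Truncating the singular value decomposition, we write $\Theta=\Theta_{lo}+\Theta_{hi}$ with
\[
\operatorname{rank}\Theta_{lo}\le(Kr)^n,\qquad\mu_j(\Theta_{lo})\le Cj^{-1/n},\qquad\|\Theta_{hi}\|\le\frac C{Kr}.
\]
Put
\[
\W_1(\nu):=\W(-1)-(\nu+1)\Theta_{hi},\qquad\W_{lo}(\nu):=\W(\nu)-\W_1(\nu).
\]
Then $\W_{lo}$ is the sum of $-(\nu+1)\Theta_{lo}$ and a uniformly bounded operator of rank at most $p$. With $\beta_j:=1+rj^{-1/n}$, we have
\begin{equation}\label{eq_A1}
\|\W_1\|\le C,\qquad\operatorname{rank}\W_{lo}\le(Kr)^n+p,\qquad\mu_j(\W_{lo})+\mu_j(\W)\le C\beta_j .
\end{equation}

Now let
\[
\M_1(\nu):=I-\big(\G(-1)+\G_{hi}(\nu)\big)\W_1(\nu).
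\]
This family is single-valued, and $\|\M_1(\nu)-\M(-1)\|\le C/K$. We fix $K$, independently of $r$, so large that $\M_1(\nu)$ has a uniformly bounded inverse. The difference
\[
Y(\nu):=\M(\nu)-\M_1(\nu)=-\G_{lo}(\nu)\W_1(\nu)-\G(\nu)\W_{lo}(\nu)
\]
is holomorphic with values in the trace class. Define
\[
\fd(\nu):=\det\big(\M_1(\nu)^{-1}\M(\nu)\big)=\det\big(I+\M_1(\nu)^{-1}Y(\nu)\big).
\]
Since $\M_1$ is single-valued, \eqref{eq_jost1} follows from \eqref{eq_factor}.

\medskip
Step 2: We estimate the singular values of $Y(\nu)$ for $\nu\in\cR_0$. Write $\delta=\delta(\nu)$. By \eqref{eq_sector}, $|k-\nu|\geq\delta(k+|\nu|)$ for $k\geq0$. So \eqref{eq_multiplier} gives $\|\G\|+\|\G_{lo}\|\le C/\delta$. With \eqref{eq_A1}, we obtain
\begin{equation}\label{eq_A2}
\mu_j(Y)\le C\delta^{-1}\beta_j,\qquad j\geq1 .
\end{equation}

For large $j$ we need a better bound. We have
\[
\G_{lo}f=(2\pi)^{-n}\int_0^{Kr}\frac{\nu+1}{k-\nu}\,\frac{k^{n-1}}{k+1}\int_{\mathbf S^{n-1}}e_{k,\alpha}\,\langle f,e_{k,-\alpha}\rangle\,d\alpha\,dk ,
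\]
and $\|e_{k,\alpha}\|_\cH\le C(1+k)$ for $k\geq0$. Replace the first factor $e_{k,\alpha}$ by its Taylor polynomial
\[
\sum_{l<\ell}\frac{k^l(y+i\alpha\cdot x)^l}{l!}.
\]
This is a harmonic polynomial of degree less than $\ell$ in $n+1$ variables. Such polynomials form a space of dimension at most $2\ell^n$, so the resulting operator has rank at most $2\ell^n$.

Since $|y+i\alpha\cdot x|\le a$ in $U$, the Taylor remainder has $\cH$-norm at most
\[
C(1+k)\sum_{l\geq\ell-1}\frac{(ak)^l}{l!}.
\]
If $k\le Kr$ and $\ell\geq C_1r$, with $C_1$ a large constant, this is at most $e^{-5\ell}$. The remaining factors contribute at most $\delta^{-1}$ times a fixed power of $r$. Hence $\mu_j(\G_{lo})\le\delta^{-1}e^{-4\ell}$ whenever $j>2\ell^n$ and $\ell\geq C_1r$. Taking the largest admissible $\ell$ gives
\[
\mu_j(\G_{lo})\le\delta^{-1}e^{-j^{1/n}},\qquad j\geq C_2r^n .
\]
As $\W_{lo}$ has rank $\mathcal O(r^n)$, we conclude that
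\begin{equation}\label{eq_A3}
\mu_j(Y)\le C\delta^{-1}e^{-j^{1/n}/2},\qquad j\geq C_3r^n .
\end{equation}

\medskip
Step 3: We prove \eqref{eq_jost2}. On $\cR_0$ we have
\[
\fd=\det(I+\M_1^{-1}Y),\qquad\fd^{-1}=\det(I-\M^{-1}Y).
\]
Let $A$ denote either $\M_1^{-1}$ or $\M^{-1}$. By Step 1, \eqref{eq_inverse} and \eqref{eq_A1}, $\mu_j(A)\le C\delta^{-1}\beta_j$. Also $\mu_{2j}(AY)\le\mu_{2j-1}(AY)\le\mu_j(A)\mu_j(Y)$. Weyl's inequality, \eqref{eq_A2} and \eqref{eq_A3} therefore give
\[
\big|\log|\fd|\big|\le2\sum_{j\le C_3r^n}\log\big(1+C\delta^{-2}\beta_j^2\big)+2\sum_{j>C_3r^n}\log\big(1+C\delta^{-2}e^{-j^{1/n}/2}\big).
\]
Since
\[
\sum_{j\le C_3r^n}\log\beta_j\le r^n\int_0^{C_3}\log(1+t^{-1/n})\,dt\le Cr^n,
\]
the first sum is at most $Cr^n(1+|\log\delta|)$. The second sum is at most $C(1+|\log\delta|)^{n+1}$. This proves \eqref{eq_jost2}.
\end{proof}

\end{document}
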